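\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\para}{\medskip\noindent}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the value of a random zero-sum game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an $n\times n$ matrix with i.i.d.\ entries of mean zero, variance one and third moment $\gamma$, having sufficiently many finite moments. We prove that the value of the zero-sum game with payoff matrix $M$ satisfies
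\[
 n\,v(M)\ \xrightarrow{\ d\ }\ \mathcal N\Bigl(-\frac{2\gamma}{3},\ \frac{\pi^2}{4}\Bigr).
\]
For Gaussian entries, we deduce that the number of pure strategies used by an optimal player is asymptotically normal with mean $n/2$ and variance $n/8$. This is half the variance of the binomial law suggested by the simulations of Faris and Maier.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

\para A real $m\times n$ matrix $M$ defines a two-player zero-sum game, whose value is
\[
 v(M)=\max_{x\in\Delta_n}\min_{y\in\Delta_m}\ip{y}{Mx},
\]
where $\Delta_n$ is the probability simplex in $\R^n$. The study of random games goes back to Thrall and Falk \cite{TF65} and to Cover \cite{Cov66}. Cover showed that for independent, symmetric, continuous entries,
\begin{equation}\label{eq:cover}
 \PP(v(M)>0)=\PP\bigl(\mathrm{Bin}(m+n-1,\tfrac12)\le n-1\bigr).
\end{equation}
This describes the sign of the value but not its size. The size was studied numerically by Faris and Maier \cite{FM87} and with the replica method by Berg and Engel \cite{BE98}. For square Gaussian matrices, Jonasson \cite{Jon04} proved that $v(M)=O(n^{-1/2})$ with high probability and suggested that the true order is $1/n$. This was recently confirmed by Cosson and Massouli\'e \cite{CM26}, who bounded the standard deviation by $O(1/n)$ and also treated Gaussian matrices with $m-n$ of order $\sqrt n$.

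\para In this paper, we address the two questions that remain. Does $n\,v(M)$ have a limit law, and how does that law depend on the entries? To our knowledge no limit theorem was known, even for Gaussian entries, and the order $1/n$ was not known for random signs. Theorem~\ref{thm:main} answers both questions.

\begin{theorem}\label{thm:main}
There is an absolute constant $p_0$ with the following property. Let $\xi$ be a real random variable with
\[
 \E\xi=0,\qquad \E\xi^2=1,\qquad \E\xi^3=\gamma,\qquad \E|\xi|^{p_0}<\infty .
\]
Let $M$ be an $m\times n$ matrix of independent copies of $\xi$, where $n\to\infty$ and $(m-n)/\sqrt n\to\lambda\in\R$. Then
\begin{equation}\label{eq:main}
 n\,v(M)\ \xrightarrow{\ d\ }\ \mathcal N\Bigl(\mu,\frac{\pi^2}{4}\Bigr),
 \qquad \mu=-\frac{2\gamma}{3}-\frac{\pi\lambda}{2\sqrt2}.
\end{equation}
If all moments of $\xi$ are finite, then all moments converge in \eqref{eq:main}. In particular, the standard deviation of $v(M)$ is then $(1+o(1))\pi/(2n)$.
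\end{theorem}

\para The rectangular case has a consequence for square games. Let $Z$ be the size of the support of an optimal strategy in an $n\times n$ Gaussian game. The simulations in \cite{FM87} suggested that $Z$ is close in law to $\mathrm{Bin}(n,\frac12)$. As steps towards the limit law, Jonasson \cite{Jon04} proved that $\E Z=(\frac12+o(1))n$ and that $0.1n<Z<0.9n$ with high probability. Theorem~\ref{thm:support} shows that
\[
 \frac{Z-n/2}{\sqrt n}\ \xrightarrow{\ d\ }\ \mathcal N\Bigl(0,\frac18\Bigr),
\]
so the binomial prediction overestimates the variance by a factor of two.

\begin{remark}
The third moment shifts the value on the scale of its fluctuations. For a square game, $\PP(v(M)>0)$ tends to $\Phi(-4\gamma/(3\pi))$, where $\Phi$ is the standard normal distribution function. Thus \eqref{eq:cover} fails even asymptotically for skewed mean-zero entries. For a square win--lose game with i.i.d.\ Bernoulli$(q)$ entries, $n(v(M)-q)$ is asymptotically normal with mean $-\frac23(1-2q)$ and variance $\frac{\pi^2}{4}q(1-q)$.
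\end{remark}

\para Our method comes from work of Letwin and Polavarapu \cite[Theorem~4.4]{LP26} on smallest singular values. They reveal independent vectors one at a time and follow the projection onto the orthogonal complement of their span. Each vector contracts the expected projection by a nearly deterministic factor, and the errors are summable. We carry this out for the nonlinear projection onto a cone of feasible strategies. Adding one constraint at a time is also the principle of the cavity method \cite{Tal11}, and the use of a projected Gaussian vector to measure a cone comes from \cite{ALMT14,GNP17}. Universality results for random conic problems, such as \cite{OT18}, locate a threshold to within $o(n)$ constraints, whereas \eqref{eq:main} requires precision $o(\sqrt n)$. We have not optimized $p_0$, and we do not treat $|m-n|\gg\sqrt n$ or the support size for non-Gaussian entries.

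\para Section~\ref{sec:2} fixes notation and outlines the argument. Section~\ref{sec:3} computes the effect of a single row. Section~\ref{sec:4} iterates this computation and proves Theorem~\ref{thm:main}, and Section~\ref{sec:5} treats the support in the Gaussian case.

\section{Preliminaries and proof overview}\label{sec:2}

\para The main new estimate is Proposition~\ref{prop:step}. It says that a random half-space lowers the statistical dimension of a cone of well-spread vectors by $\frac12$ on average, and it identifies the next term in the expansion.

\subsection{Notation and conventions}\label{sec:2.1}

We write $\|\cdot\|$ for the Euclidean norm, $\one$ for the all-ones vector, and $\varphi_0=(2\pi)^{-1/2}$. The functions $z_\pm=\max(\pm z,0)$ act on vectors coordinatewise. The vector $g\in\R^n$ is standard Gaussian and independent of $M$. A constant with a numerical subscript belongs to the statement with that number.

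\para A \emph{cone} always means a closed convex cone. For a cone $K$ with polar $K^\circ$, let $\Pi_K$ be the nearest-point projection onto $K$, and put
\[
 f_K(y)=\|\Pi_Ky\|^2,\qquad \delta(K)=\E f_K(g).
\]
The number $\delta(K)$ is the statistical dimension of $K$. We use the standard identities
\[
 \sqrt{f_K(y)}=\max_{x\in K,\ \|x\|\le1}\ip yx=\operatorname{dist}(y,K^\circ),\qquad
 \ip y{\Pi_Ky}=f_K(y),\qquad \nabla f_K=2\Pi_K .
\]
In particular, $\sqrt{f_K}$ is convex and $1$-Lipschitz. Expanding the inequality $\|y-x\|^2\ge\|y-\Pi_Ky\|^2+\|\Pi_Ky-x\|^2$ gives
\begin{equation}\label{eq:strong}
 \|\Pi_Ky-x\|^2\le f_K(y)-2\ip yx+\|x\|^2\qquad (x\in K).
\end{equation}
The polar of $K'=\{x\in K:\ip bx\ge0\}$ is the closure of $K^\circ-\R_+b$, and therefore
\begin{equation}\label{eq:inf}
 f_{K'}(y)=\inf_{t\ge0}f_K(y+tb).
\end{equation}

\para Until the end of Section~\ref{sec:4}, we fix a small $\varepsilon>0$, put $L=n^\varepsilon$, and take $n$ large. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, it fails with probability at most $n^{-D}$ for all large $n$, uniformly in the cones and parameters involved. We write $X=\tO(Y)$ if $|X|\le L^CY$ w.o.p., where $C$ is an absolute constant. Only finitely many such exponents occur, and we take $\varepsilon$ so small that $L^C\le n^{0.001}$ for each of them. Our random variables have polynomially bounded second moments, so these bounds pass to expectations and conditional expectations. Gaussian concentration gives, w.o.p.,
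\begin{equation}\label{eq:conc}
 \bigl|\sqrt{f_K(g)}-\sqrt{\delta(K)}\bigr|\le L .
\end{equation}

\para We may assume that $|\xi|\le L$. Indeed, take $p_0=4/\varepsilon$ and condition each entry on having absolute value at most $L/2$. The old and new matrices can be coupled to agree with probability $1-O(n^{-2})$, and the first three moments change by $O(n^{-3})$. Standardizing the new entries applies the same affine map to the value, which changes $n\,v(M)$ by $o(1)$. If all moments of $\xi$ are finite, the two matrices agree w.o.p. Since $|v(M)|\le\max|M_{ij}|$, boundedness of the moments of $n\,v(M)$ is then also unaffected. In the estimates below, $\gamma$ denotes the third moment after truncation.

\subsection{Overview of the proof}\label{sec:2.2}

Extend the rows of $M$ to an i.i.d.\ sequence $X_1,X_2,\dots$, and fix a real number $s$ with $|s|\le n^{0.01}$. Put $w=s/n$. We restrict the column player to the cone
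\[
 \cC=\Bigl\{x\in\R_+^n:\ \|x\|_\infty\le \frac Ln\ip{\one}{x}\Bigr\}.
\]
Every unit vector $u\in\cC$ satisfies
\begin{equation}\label{eq:flat}
 \|u\|_\infty\le L/\sqrt n,\qquad \sqrt{n/L}\le\ip\one u\le\sqrt n .
\end{equation}
Moreover $\Pi_\cC g=g_+$ w.o.p., so $\delta(\cC)=n/2+o(1)$. For a cone $K\subseteq\cC$, define
\[
 K_k=\{x\in K:\ \ip{X_l-w\one}{x}\ge0\ \text{ for all } l\le k\}.
\]
If $K_m\ne\{0\}$, then normalizing a nonzero element of $K_m$ shows that $n\,v(M)\ge s$.

\para Starting from $K=\cC$, we show that each row multiplies $\E\exp(i\theta f_{K_k}(g))$ by an explicit factor, up to a summable error. This gives a central limit theorem for $\delta(K_k)$ shortly before the cone disappears, and hence a lower bound for $\PP(n\,v(M)\ge s)$. We never have to prove that a cone is trivial, or that an optimal strategy lies in $\cC$. The minimax theorem gives $v(-M^\top)=-v(M)$, so the matching upper bound follows by exchanging the players.

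\section{The effect of one row}\label{sec:3}

\para Throughout this section, $a$ is a row of $M$ and $b=a-w\one$. We begin with three lemmas. The first is an Edgeworth expansion that needs no smoothness of the summands. Let
\[
 G(\tau)=\E(\tau+g_1)_-,\qquad\text{so that}\qquad G'(\tau)=-\Phi(-\tau),\quad G''(\tau)=\varphi_0e^{-\tau^2/2}.
\]

\begin{lemma}\label{lem:edge}
Let $S$ be a finite sum of independent centered random variables, each bounded in absolute value by $\eta\le1$. Put $\sigma^2=\E S^2$ and $\kappa=\E S^3$, and suppose that $|\sigma^2-1|\le\frac14$. Then, uniformly in $\tau\in\R$,
\[
 \E(\tau+S)_-=G(\tau)+\frac{\sigma^2-1}{2}G''(\tau)+\frac\kappa6G'''(\tau)+O\bigl(\eta^2+(\sigma^2-1)^2\bigr).
\]
\end{lemma}

\begin{proof}
Put $P(\theta)=\frac{\sigma^2-1}2(i\theta)^2+\frac\kappa6(i\theta)^3$, and let $\nu$ be the signed measure with Fourier transform $\hat\nu(\theta)=e^{-\theta^2/2}(1+P(\theta))$. The three main terms add up to $\int(\tau+z)_-\,d\nu(z)$. Since $\nu$ has mass one and mean zero, and $2z_-=|z|-z$, it suffices to compare $\E|\tau+S|$ with $\int|\tau+z|\,d\nu(z)$.

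Note that $|\kappa|\le2\eta$. For a small absolute $c>0$ and $|\theta|\le c/\eta$, Taylor expansion of each factor gives
\[
 \E e^{i\theta S}=e^{-\theta^2/2+R},\qquad R=P(\theta)+O(\eta^2\theta^4),\qquad |R|\le\theta^2/4 .
\]
Let $V$ be independent of $S$ and symmetric, with $\E V^2=O(\eta^2)$ and with characteristic function vanishing outside $[-c/\eta,c/\eta]$. A rescaling of the density proportional to $(\sin z/z)^4$ will do. Then, for all $\theta$,
\[
 \bigl|\E e^{i\theta(S+V)}-\hat\nu(\theta)\bigr|\le C\bigl(\eta^2+(\sigma^2-1)^2\bigr)\theta^2e^{-\theta^2/8}.
\]
The formula $|z|=\frac2\pi\int_0^\infty(1-\cos\theta z)\theta^{-2}\,d\theta$ now gives the desired comparison with $S+V$ in place of $S$. Finally, the Berry--Esseen theorem gives $\PP(|\tau+S|\le z)\le C(z+\eta)$. By the symmetry of $V$,
\[
 0\le\E|\tau+S+V|-\E|\tau+S|=\E\bigl(|V|-|\tau+S|\bigr)_+\le C\,\E\bigl[|V|(|V|+\eta)\bigr]=O(\eta^2).\qedhere
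\]
\end{proof}

\para The second lemma controls the term through which the third moment enters a conditional mean.

\begin{lemma}\label{lem:width}
Let $K$ be a cone with $\delta(K)\ge1$. Then, w.o.p., every unit vector $u\in K$ satisfies $|\sum_j(g_j^2-1)u_j|\le L\sqrt{\delta(K)}$.
\end{lemma}

\begin{proof}
Let $z=\pm(g_j^2-1)_{j\le n}$, let $z'$ be an independent copy, and let $\epsilon$ be a vector of independent signs. Put $p=\log^2n$ and $F=f_K^{p/2}$, which is convex and $p$-homogeneous. Symmetrization, contraction, and Jensen's inequality give
\[
 \E F(z)\le\E F(z-z')\le\E\|z-z'\|_\infty^p\,\E F(\epsilon)\le (Cp)^p\,\E F(g).
\]
By Gaussian concentration, $\E F(g)\le(\sqrt{\delta(K)}+C\sqrt p)^p$. Markov's inequality finishes the proof.
\end{proof}

\para The third lemma says that a small multiple of $b$ can be hidden inside $g$. For $n^{0.4}\le d\le n$, set
\[
 T=L^3/\sqrt d,\qquad c_t=\sqrt{1+t^2},\qquad e_d=\sqrt n\,d^{-3/2}+n^{-0.98}.
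\]
Note that $1/d\le e_d\le2n^{-0.1}$.

\begin{lemma}\label{lem:chi}
For $0\le t\le T$ and every function $H$ with $\E|H(c_tg)|^2<\infty$,
\[
 |\E H(g+tb)-\E H(c_tg)|\le\tO(e_d)\,\bigl(\E|H(c_tg)|^2\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\rho=t/c_t$, and let $\mathrm{He}_k$ be the monic Hermite polynomials. By Mehler's formula, the $\chi^2$-divergence of $(g_1+tb_1)/c_t$ from the standard Gaussian law is
\[
 \chi=\sum_{k\ge1}\rho^{2k}\bigl(\E\,\mathrm{He}_k(b_1)\bigr)^2/k!\,.
\]
The first two expectations are $-w$ and $w^2$. Since $\mathrm{He}_k(z)=\E(z+ig_1)^k$ and $|b_1|\le2L$, the $k$-th is at most $(3L\sqrt k)^k$ in absolute value. Hence $\chi\le2T^2w^2+CL^6T^6$, and $n\chi=\tO(n^{-0.98}/d+n/d^3)=\tO(e_d^2)$. The divergence of the $n$-fold products is $(1+\chi)^n-1\le2n\chi$. Now apply Cauchy--Schwarz.
\end{proof}

\para We can now state the main estimate. Let $K\subseteq\cC$ be a cone with $d=\delta(K)\ge n^{0.4}$. Write $\Pi_Kg=ru$, where $r\ge0$ and $u\in K$ is a unit vector, and define
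\[
 \alpha_1=w\sum_ju_j,\qquad \alpha_2=\frac1{r^2}\sum_j(g_j^2-1)u_j,\qquad
 \alpha_3=\frac1r\sum_jg_ju_j^2,\qquad \alpha_4=\sum_ju_j^3 .
\]
Let $\cG$ be the event that $\|g\|_\infty\le L$, $|r-\sqrt d|\le L$ and $r^2|\alpha_2|\le L\sqrt d$. It holds w.o.p., by \eqref{eq:conc} and Lemma~\ref{lem:width}. On $\cG$ we have, using \eqref{eq:flat},
\begin{equation}\label{eq:sizes}
 |\alpha_1|\le n^{-0.49},\qquad \alpha_2,\alpha_3,\alpha_4=\tO(d^{-1/2}).
\end{equation}
Set $\Theta=0$ off $\cG$, and on $\cG$ set
\begin{equation}\label{eq:theta}
 \Theta=\varphi_0\Bigl(2\alpha_1-\frac{2\gamma}3\alpha_2+\gamma\alpha_3-\frac\gamma3\alpha_4\Bigr).
\end{equation}

\begin{proposition}\label{prop:step}
Let $K$ be as above and $K'=\{x\in K:\ip bx\ge0\}$. Then $0\le f_K(g)-f_{K'}(g)=\tO(1)$. Moreover, if $\phi:\R\to\mathbb C$ has bounded derivatives of orders one, two and three, then
\begin{align*}
 \E\bigl[\phi(f_K(g))-\phi(f_{K'}(g))\bigr]
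 ={}&\E\Bigl[\Bigl(\frac12+\Theta\Bigr)\phi'(r^2)+\frac14\phi''(r^2)\Bigr]\\
 &+\tO\bigl(e_d\|\phi'\|_\infty+n^{-0.1}\|\phi''\|_\infty+\|\phi'''\|_\infty\bigr).
\end{align*}
\end{proposition}

\begin{proof}
\textbf{An exact formula.} Let $W(t)=\ip b{\Pi_K(g+tb)}$. The convex function $t\mapsto f_K(g+tb)$ has derivative $2W(t)$, so $W$ is nondecreasing. By \eqref{eq:inf},
\begin{equation}\label{eq:exact}
 \phi(f_K(g))-\phi(f_{K'}(g))=2\int_0^\infty\phi'\bigl(f_K(g+tb)\bigr)\,W(t)_-\,dt .
\end{equation}

\para\textbf{Conditioning on the perturbed vector.} Fix $t\le T$. Given $g+tb=y$, the projection $\Pi_Ky$ is fixed and the coordinates of $a$ are still independent. The law of $a_j$ is the law of $\xi$ reweighted by a multiple of
\[
 \exp\bigl((ty_j+t^2w)a_j-t^2a_j^2/2\bigr).
\]
Write $\E^y$ for expectation under this product law, which is defined for every $y$.

With Lemma~\ref{lem:chi} in mind, we evaluate at $y=c_tg$ for $g\in\cG$. Then $\Pi_Ky=c_tru$. Since $|w|\le T$ and $|a_j|\le L$, the normalized weight equals
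\[
 1+tg_ja_j+\frac{t^2}2(g_j^2-1)(a_j^2-1)+\tO(T^3).
\]
Under $\E^y$, the mean, variance and third central moment of $a_j$ are therefore
\[
 tg_j+\frac\gamma2t^2(g_j^2-1)+\tO(T^3),\qquad 1+\gamma tg_j+\tO(T^2),\qquad \gamma+\tO(T).
\]
Put $\tau=tr\le2L^3$, and recall that $\ip gu=r$. Summing over $j$ and using \eqref{eq:flat}, we find that the mean, variance and third central moment of $\ip bu$ are
\begin{equation}\label{eq:cumulants}
 \tau-\alpha_1+\frac\gamma2\tau^2\alpha_2,\qquad 1+\gamma\tau\alpha_3,\qquad \gamma\alpha_4,
\end{equation}
each up to an error $\tO(e_d)$. The centered summands are bounded by $2L^2/\sqrt n$. By \eqref{eq:sizes}, a product of any two of the $\alpha$'s is $\tO(e_d)$. Lemma~\ref{lem:edge} and Taylor's formula thus give, uniformly for $t\le T$ and $g\in\cG$,
\begin{equation}\label{eq:expansion}
 \E^y\ip bu_-=G(\tau)+\Bigl(\frac\gamma2\tau^2\alpha_2-\alpha_1\Bigr)G'(\tau)
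 +\frac\gamma2\tau\alpha_3G''(\tau)+\frac\gamma6\alpha_4G'''(\tau)+\tO(e_d).
\end{equation}

\para\textbf{Removing large $t$.} At $t=T$, the mean in \eqref{eq:cumulants} is at least $L^3/2$. By Hoeffding's inequality, the conditional probability that $\ip b{\Pi_Ky}\le0$ is then at most $e^{-cL^4}$. Applying Lemma~\ref{lem:chi} to this conditional probability, as a function of $y$, shows that $W(T)>0$ w.o.p. On that event the integrand in \eqref{eq:exact} vanishes for $t>T$. The integral over $t>T$ is always at most $\|\phi'\|_\infty\|g\|^2$ in absolute value, so its expectation is negligible.

Hoeffding's inequality, conditionally on $g$, also gives $W(0)=\tO(\sqrt d)$. Taking $\phi(z)=z$ in \eqref{eq:exact}, we obtain $f_K(g)-f_{K'}(g)\le2TW(0)_-=\tO(1)$ w.o.p. This is the first assertion.

\para\textbf{Integration.} Let $H_t(y)=\phi'(f_K(y))\,\E^y\ip b{\Pi_Ky}_-$. It remains to evaluate $2\int_0^T\E H_t(g+tb)\,dt$. By \eqref{eq:expansion}, the $L^2$ norm of $H_t(c_tg)$ is $\tO(\sqrt d\,\|\phi'\|_\infty)$. Since $T\sqrt d=L^3$, Lemma~\ref{lem:chi} lets us replace $g+tb$ by $c_tg$ at a total cost $\tO(e_d\|\phi'\|_\infty)$. On $\cG$,
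\[
 H_t(c_tg)\,dt=c_t\,\phi'(r^2+\tau^2)\,\E^y\ip bu_-\,d\tau ,
\]
where $c_t=1+\tO(1/d)$ and $\phi'(r^2+\tau^2)=\phi'(r^2)+\tau^2\phi''(r^2)+\tO(\|\phi'''\|_\infty)$. Insert \eqref{eq:expansion}. The range of $\tau$ is $[0,Tr]$ with $Tr\ge L^3/2$, so the explicit terms may be integrated over $[0,\infty)$ with negligible error. These integrals are
\[
 \int G=\frac14,\quad \int\tau^2G=\frac18,\quad \int G'=\int G'''=-\varphi_0,\quad
 \int\tau^2G'=-\frac{2\varphi_0}3,\quad \int\tau G''=\varphi_0 .
\]
The coefficient of $\phi'(r^2)$ is therefore $\frac12+\Theta+\tO(e_d)$. By \eqref{eq:sizes}, the coefficient of $\phi''(r^2)$ is $\frac14+\tO(n^{-0.1})$. The complement of $\cG$ contributes a negligible amount.
\end{proof}

\section{The lower bound on the value}\label{sec:4}

\para We now reveal the rows in order. For a deterministic cone $K\subseteq\cC$, let $d_k=\delta(K_k)$, which is a function of the first $k$ rows. Let $\nu$ be the first $k$ for which $d_k<n^{0.4}$. Our first use of Proposition~\ref{prop:step} needs only the size of $\Theta$.

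\begin{lemma}\label{lem:track}
Suppose that $\delta=\delta(K)\ge n^{0.4}$. There are random variables $\beta_l\in[1/L,1]$ such that, w.o.p., $\nu\le4\delta$ and for all $k\le\nu$,
\[
 \Bigl|d_k-\delta+\frac k2+\frac s{\sqrt n}\sum_{l<k}\beta_l\Bigr|\le L^{C_{4.1}}\bigl(\sqrt\delta+n^{0.3}\bigr).
\]
\end{lemma}

\begin{proof}
On $\{l<\nu\}$, condition on the first $l$ rows and apply Proposition~\ref{prop:step} to $K_l$ with $\phi(z)=z$. By \eqref{eq:flat} and \eqref{eq:sizes},
\begin{equation}\label{eq:drift}
 \E[d_l-d_{l+1}\mid X_1,\dots,X_l]=\frac12+\frac{s\beta_l}{\sqrt n}+\tO\bigl(d_l^{-1/2}+e_{d_l}\bigr),
\end{equation}
where $\beta_l=2\varphi_0n^{-1/2}\,\E_g[\ip\one u;\cG]\in[1/L,1]$. The proposition also gives $0\le d_l-d_{l+1}=\tO(1)$. Truncating the increments at a power of $L$ has a negligible effect on their conditional means. Azuma's inequality therefore shows that, simultaneously for $l\le k\le\min(\nu,3n)$, the difference $d_l-d_k$ equals the sum of the corresponding drifts \eqref{eq:drift} up to $\tO(\sqrt{k-l})$.

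Each drift is at least $0.4$, so $d_l-d_k\ge(k-l)/3-L^C$. Taking $l=0$ and using $\delta\le n/2$ gives $\nu\le4\delta$. Taking $k=\nu-1$ gives $d_l\ge(n^{0.4}+\nu-l)/4$ for $l<\nu$. Consequently,
\[
 \sum_{l<\nu}\bigl(d_l^{-1/2}+e_{d_l}\bigr)\le C\bigl(\sqrt\delta+n^{0.3}\bigr).
\]
Summing \eqref{eq:drift} proves the lemma.
\end{proof}

\para This already locates the value up to a power of $L$.

\begin{corollary}\label{cor:tail}
With overwhelming probability, $n\,v(M)\ge-L^{C_{4.2}}$.
\end{corollary}

\begin{proof}
Take $K=\cC$ and $s=-L^{C_{4.2}}$, where $C_{4.2}=C_{4.1}+3$. For $k\le\nu$, Lemma~\ref{lem:track} gives
\[
 d_k\ge\frac{n-k}2+\frac{|s|k}{L\sqrt n}-2L^{C_{4.1}}\sqrt n .
\]
The right side is affine in $k$ and exceeds $\sqrt n$ at both $k=0$ and $k=m$. Hence $\nu>m$, and $K_m\ne\{0\}$.
\end{proof}

\para For the rest of this section we assume that $|s|\le L^{C_{4.2}}$. The sum in Lemma~\ref{lem:track} can then be absorbed into the error.

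\begin{corollary}\label{cor:survive}
Let $K\subseteq\cC$ be a cone with $\delta=\delta(K)$. With overwhelming probability, for all $0\le k\le2\delta-L^{C_{4.3}}(\sqrt\delta+n^{0.4})$, we have
\[
 K_k\ne\{0\}\qquad\text{and}\qquad d_k=\delta-k/2+\tO\bigl(\sqrt\delta+n^{0.3}\bigr).
\]
\end{corollary}

\begin{proof}
The range is empty unless $\delta\ge n^{0.4}$. Since $|s|\nu/\sqrt n=\tO(\sqrt\delta)$, Lemma~\ref{lem:track} gives the formula for $k\le\nu$. If $C_{4.3}$ is large enough, the formula gives $d_k\ge n^{0.4}$ in the stated range, so $\nu$ lies beyond that range.
\end{proof}

\para From here on, $K_k$ denotes the sequence started from $K=\cC$. Put
\[
 k_0=\lfloor n-n^{0.9}\rfloor,\qquad \zeta=\frac{\sqrt2}\pi\Bigl(s+\frac{2\gamma}3\Bigr).
\]
To see the scale $1/n$, we must evaluate $\Theta$. We do so by applying Corollary~\ref{cor:survive} to a smaller cone, which produces a feasible vector with prescribed statistics. That vector is nearly optimal, so \eqref{eq:strong} places it close to the projection. This use of strong convexity is familiar from the Gaussian min--max literature; see \cite{TOH15}.

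\begin{lemma}\label{lem:profile}
For $k\le k_0$, the quantity \eqref{eq:theta} associated with $K_k$ satisfies $\Theta=\zeta/\sqrt n+\tO(n^{-0.59})$, where the probability is over the rows and $g$.
\end{lemma}

\begin{proof}
Define $\rho>0$ by $\rho^2n=n-k-n^{0.51}$, so that $n^{-0.1}/2\le\rho^2<1$. By Corollary~\ref{cor:survive} and \eqref{eq:conc}, w.o.p.,
\begin{equation}\label{eq:radius}
 r^2=f_{K_k}(g)=\rho^2n/2+O(n^{0.51}).
\end{equation}

\para\textbf{A feasible vector.} Let $Q_0=Q_0(g)$ be the set of $q\in\cC\cap[0,L]^n$ for which each of the following relations holds with error at most $L\sqrt n$:
\begin{align}
 \sum_jq_j&\approx\varphi_0n,& \sum_jg_jq_j&\approx\rho n/2,& \sum_j(g_j^2-1)q_j&\approx\varphi_0\rho^2n,\label{eq:linear}\\
 \sum_jq_j^2&\approx n/2,& \sum_jq_j^3&\approx2\varphi_0n,& \sum_jg_jq_j^2&\approx2\varphi_0\rho n.\label{eq:nonlinear}
\end{align}
Let $Q$ be the convex hull of $Q_0$. It is compact and does not contain the origin, so it generates a cone $K^g\subseteq\cC$.

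Let $z$ be a further independent standard Gaussian vector, and put $q^*=(\rho g+\sqrt{1-\rho^2}\,z)_+$. For $q=q^*$, each sum above has i.i.d.\ terms. Gaussian integration by parts shows that its expectation is the stated right side, and that $\E\ip z{q^*}=\sqrt{1-\rho^2}\,n/2$. Thus, w.o.p., $q^*\in Q_0$ and
\[
 \sqrt{f_{K^g}(z)}\ge\ip z{q^*}/\|q^*\|\ge\sqrt{(1-\rho^2)n/2}-O(L).
\]
Applying \eqref{eq:conc} in the variable $z$, we conclude that, w.o.p.\ in $g$,
\[
 2\delta(K^g)\ge k+n^{0.51}-O(L\sqrt n).
\]
The rows are independent of $g$, so Corollary~\ref{cor:survive} applies to $K^g$ conditionally on $g$. It shows that, w.o.p., there is a vector $q\in Q\cap K_k$.

\para\textbf{The statistics of $q$.} By convexity, $q$ satisfies \eqref{eq:linear} and $\|q\|^2\le n/2+L\sqrt n$. Apply \eqref{eq:strong} with $x=\rho q$ and use \eqref{eq:radius}. This gives
\[
 0\le\|ru-\rho q\|^2\le\rho^2\bigl(\|q\|^2-n/2\bigr)+O(n^{0.51}).
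\]
It follows that
\begin{equation}\label{eq:close}
 \|ru-\rho q\|^2=O(n^{0.51}),\qquad \|q\|^2=n/2+O(n^{0.61}).
\end{equation}
When $\|g\|_\infty\le L$, the four functions $3L\|q\|^2\pm\sum_jq_j^3$ and $L\|q\|^2\pm\sum_jg_jq_j^2$ are convex on $[0,L]^n$. Each is therefore bounded on $Q$ by its maximum on $Q_0$. Subtracting the value of $\|q\|^2$ given by \eqref{eq:close}, we see that $q$ satisfies all of \eqref{eq:nonlinear} with error $\tO(n^{0.61})$.

\para\textbf{The statistics of $u$.} Put $\hat q=\sqrt{2/n}\,q$. By \eqref{eq:radius} and \eqref{eq:close},
\[
 r=\rho\sqrt{n/2}\,\bigl(1+O(n^{-0.39})\bigr)\ge cn^{0.45},\qquad \|u-\hat q\|=O(n^{-0.195}).
\]
Both $u$ and $\hat q$ have coordinates of size $\tO(n^{-1/2})$. By Cauchy--Schwarz, replacing $u$ by $\hat q$ changes $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ by $\tO(\|u-\hat q\|)$ times $n^{-1/2}$, $\sqrt n/r^2$, $1/r$ and $n^{-1/2}$, respectively. Each of these changes is $\tO(n^{-0.59})$. Substituting \eqref{eq:linear} and \eqref{eq:nonlinear} now yields
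\[
 (\alpha_1,\alpha_2,\alpha_3,\alpha_4)=\frac{(s,2,4,4)}{\sqrt{\pi n}}+\tO(n^{-0.59}).
\]
Hence $\Theta=\varphi_0(2s+\frac43\gamma)/\sqrt{\pi n}+\tO(n^{-0.59})$, as claimed.
\end{proof}

\para Since $\Theta$ is essentially deterministic, Proposition~\ref{prop:step} becomes a multiplicative recursion. Define
\[
 Y_s=\frac{d_{k_0}-(n-k_0)/2}{\sqrt n}+\zeta .
\]

\begin{proposition}\label{prop:clt}
For every fixed $R$, uniformly for $|\omega|\le R$ and $|s|\le L^{C_{4.2}}$,
\[
 \E e^{i\omega Y_s}=e^{-\omega^2/4}+\tO(n^{-0.05}).
\]
\end{proposition}

\begin{proof}
Let $\theta=\omega/\sqrt n$ and $\psi_k=\E\exp(i\theta f_{K_k}(g))$. For $k<k_0$, Corollary~\ref{cor:survive} gives $d_k\ge n^{0.9}/4$ w.o.p., and then $e_{d_k}=O(n^{-0.85})$. Apply Proposition~\ref{prop:step} conditionally on the first $k$ rows, with $\phi(z)=e^{i\theta z}$, and use Lemma~\ref{lem:profile}. We obtain
\begin{align*}
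 \psi_{k+1}&=\Bigl(1-i\theta\Bigl(\frac12+\frac\zeta{\sqrt n}\Bigr)+\frac{\theta^2}4\Bigr)\psi_k+\tO(n^{-1.09})\\
 &=\exp\Bigl(-i\theta\Bigl(\frac12+\frac\zeta{\sqrt n}\Bigr)+\frac{3\theta^2}8\Bigr)\psi_k+\tO(n^{-1.09}).
\end{align*}
Any product of at most $n$ of these exponential factors has modulus at most $e^{R^2}$. The accumulated error is therefore $\tO(n^{-0.09})$.

With overwhelming probability $f_\cC(g)=\sum_j(g_j)_+^2$, a sum of i.i.d.\ terms with mean $\frac12$ and variance $\frac54$. Thus $\psi_0=\exp(i\theta n/2-5\omega^2/8)+O(n^{-1/2})$. Since $k_0/n=1+O(n^{-0.1})$, iteration gives
\[
 \psi_{k_0}=\exp\bigl(i\theta(n-k_0)/2-i\omega\zeta-\omega^2/4\bigr)+\tO(n^{-0.09}).
\]
Finally, $d_{k_0}\le n^{0.9}$ w.o.p., so \eqref{eq:conc} gives $f_{K_{k_0}}(g)=d_{k_0}+\tO(n^{0.45})$. This replacement accounts for the stated error.
\end{proof}

\para It remains to reveal the last rows and to exchange the players.

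\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $v=v(M)$ and $\lambda_n=(m-n)/\sqrt n$. Condition on the first $k_0$ rows and apply Corollary~\ref{cor:survive} to the cone $K_{k_0}$ and the remaining rows. Outside an event of probability $n^{-D}$, we have $K_m\ne\{0\}$ whenever $m-k_0\le2d_{k_0}-2n^{0.46}$. In terms of $Y_s$, this says that
\begin{equation}\label{eq:onesided}
 \PP(nv<s)\le\PP\bigl(Y_s<\zeta+\lambda_n/2+n^{-0.04}\bigr)+n^{-D}.
\end{equation}
By Proposition~\ref{prop:clt}, $Y_s$ converges in law to $\mathcal N(0,\frac12)$. Hence, for each fixed $s$,
\[
 \limsup_{n\to\infty}\PP(nv<s)\le\Phi\Bigl(\frac2\pi(s-\mu)\Bigr).
\]
The matrix $-M^\top$ has value $-v$ and satisfies the hypotheses of the theorem with $(-\gamma,-\lambda)$ in place of $(\gamma,\lambda)$. The same bound for this matrix reads $\limsup\PP(mv>s)\le1-\Phi(\frac2\pi(s-\mu))$. Since $m/n\to1$, the two bounds prove \eqref{eq:main}.

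\para Suppose now that all moments of $\xi$ are finite, and fix an integer $p\ge1$. For $y\ge1$, consider
\[
 F_y(z)=\Bigl(1-\frac{\sin(z/y)}{z/y}\Bigr)^p .
\]
This function satisfies $0\le F_y(z)\le(z/y)^{2p}$, and $F_y(z)\ge7^{-p}$ for $|z|\ge y$. It is the Fourier transform of a signed measure on $[-p,p]$ of total variation at most $2^p$. Proposition~\ref{prop:clt} therefore gives
\[
 \PP(|Y_s|\ge y)\le C_py^{-2p}+\tO(n^{-0.05}),
\]
uniformly in $s$. By \eqref{eq:onesided}, $\PP(nv<-y)\le C_p'y^{-2p}+\tO(n^{-0.05})$ for $1\le y\le L^{C_{4.2}}$. Corollary~\ref{cor:tail} and the bound $|v|\le L$ handle larger $y$. Integrating, we get
\[
 \E(nv)_-^p\le C_p''+L^{pC_{4.2}+C}n^{-0.05},
\]
which is bounded if $\varepsilon$ is small in terms of $p$. The same argument for $-M^\top$ bounds $\E(nv)_+^p$. As $p$ is arbitrary, all moments converge.
\end{proof}

\section{The support for Gaussian entries}\label{sec:5}

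\para In this section the entries are standard Gaussian. Almost surely, the column and row players have unique optimal strategies $x^*$ and $y^*$, and their supports have the same size. This is the usual nondegeneracy of linear programs, which can fail only when one of finitely many nonzero polynomials in the entries vanishes; see also \cite{Jon04}.

\begin{theorem}\label{thm:support}
Let $M$ be an $n\times n$ matrix with i.i.d.\ $\mathcal N(0,1)$ entries, and let $Z$ be the size of the support of $x^*$. Then $(Z-n/2)/\sqrt n$ converges in distribution to $\mathcal N(0,\frac18)$.
\end{theorem}

\para We will express the factorial moments of $n-Z$ through the value of a rectangular game. Besides Theorem~\ref{thm:main}, we need Gordon's comparison inequality \cite{Gor88} in the form given in \cite[Theorem~3]{TOH15}. If $M$ is an $m\times n$ standard Gaussian matrix, $U\subset\R^m$ is compact, and $h\in\R^m$ is a standard Gaussian vector independent of $g$, then for every real $z$,
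\begin{equation}\label{eq:gordon}
 \PP\Bigl(\min_{y\in U}\max_{x\in\Delta_n}\ip y{Mx}<z\Bigr)
 \le2\,\PP\Bigl(\min_{y\in U}\max_{x\in\Delta_n}\bigl\{\|y\|\ip gx+\|x\|\ip hy\bigr\}\le z\Bigr).
\end{equation}
The tail bound in the next lemma is a version of the concentration result of \cite{CM26}. We include a short proof.

\begin{lemma}\label{lem:gauss}
Let $M$ be an $m\times n$ standard Gaussian matrix with $(m-n)/\sqrt n\to\lambda$. There are $C,c>0$ such that $\PP(n|v(M)|>s)\le Ce^{-cs^2}$ for $0\le s\le\sqrt n$. Moreover, $\sqrt m\,\|y^*\|\to\sqrt\pi$ in probability.
\end{lemma}

\begin{proof}
With probability at least $1-Ce^{-cn}$, the strategy $x=g_+/\|g_+\|_1$ is defined and satisfies $n^{-1/2}\le\|x\|\le C_0n^{-1/2}$, where $C_0\ge1$ is absolute. For $y\in\Delta_m$ and any real $t$, we have $\ip hy=\ip{h+t\one}y-t$. Hence
\begin{equation}\label{eq:aux}
 \|y\|\ip gx+\|x\|\ip hy\ge\|x\|\Bigl[\bigl(\|g_+\|-\|(h+t\one)_-\|\bigr)\|y\|-t\Bigr].
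\end{equation}
The function $\psi(t)=(\E(t+g_1)_-^2)^{1/2}$ has negative derivative, with $\psi(0)=1/\sqrt2$ and $\psi'(0)=-1/\sqrt\pi$.

For the tail bound, let $s>0$ and take $t=s/(2C_0\sqrt n)$. Then
\[
 \E\|g_+\|-\E\|(h+t\one)_-\|\ge\sqrt{n/2}-1-\sqrt m\,\psi(t)\ge cs-C .
\]
By Gaussian concentration, $\|g_+\|\ge\|(h+t\one)_-\|$ with probability at least $1-Ce^{-cs^2}$. In that case \eqref{eq:aux} is at least $-s/(2n)$ for every $y\in\Delta_m$. Inequality \eqref{eq:gordon} with $U=\Delta_m$ bounds the lower tail of $v(M)$. Passing to $-M^\top$ bounds the upper tail.

For the second assertion, fix a small $\eta>0$ and write $R=\sqrt m\,\|y\|$. For fixed $t$, the square bracket in \eqref{eq:aux} equals
\[
 R\bigl(\psi(0)-\psi(t)+o(1)\bigr)-t,
\]
where $o(1)$ tends to zero in probability and does not depend on $y$. For a small fixed $t>0$, this exceeds a positive constant for all $R\ge\sqrt\pi+\eta$. For a small fixed $t<0$, the same holds for all $R\le\sqrt\pi-\eta$. Apply \eqref{eq:gordon} to $U=\{y\in\Delta_m:|R-\sqrt\pi|\ge\eta\}$. With probability tending to one, every $y\in U$ concedes at least $c(\eta)/\sqrt n$, which exceeds $v(M)$. Hence $y^*\notin U$.
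\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Fix $\kappa>0$, and let $k$ be an integer with $k/\sqrt n\to\kappa$. Delete the last $k$ columns of $M$. Let $v'$ be the value of the smaller game, and let $y'$ be its optimal row strategy.

We claim that, almost surely, $x^*$ vanishes on the deleted columns if and only if each of them has inner product at most $v'$ with $y'$. If the inequalities hold, then the optimal pair of the smaller game, padded with zeros, is optimal for $M$. Conversely, if $x^*$ vanishes there, then $v'=v(M)$ and $y^*$ is optimal in the smaller game. Thus $y'=y^*$, and the inequalities hold.

The deleted columns are independent of $(v',y')$, and the columns of $M$ are exchangeable. Therefore
\begin{equation}\label{eq:factorial}
 \E B_k=\E\Bigl[\bigl(2\Phi(v'/\|y'\|)\bigr)^k\Bigr],\qquad\text{where}\quad
 B_k=2^k\binom{n-Z}{k}\Big/\binom nk .
\end{equation}
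By Theorem~\ref{thm:main} with $\lambda=\kappa$, the variable $nv'$ converges in law to $\mathcal N(-\pi\kappa/(2\sqrt2),\pi^2/4)$. By Lemma~\ref{lem:gauss},
\[
 k\log\bigl(2\Phi(v'/\|y'\|)\bigr)-\frac{\sqrt2\,\kappa}{\pi}\,nv'\to0\qquad\text{in probability}.
\]
Since $\|y'\|\ge n^{-1/2}$, the variable on the right of \eqref{eq:factorial} is at most $\min\{2^k,\exp(C\kappa nv'_+)\}$. The tail bound in Lemma~\ref{lem:gauss} shows that it is bounded in $L^2$. Consequently,
\begin{equation}\label{eq:limit}
 \E B_k\to\exp\bigl(-\kappa^2/2+\kappa^2/4\bigr)=e^{-\kappa^2/4}.
\end{equation}

\para Put $U_n=(n/2-Z)/\sqrt n$. The variable $B_k$ is a nondecreasing function of $U_n$. Uniformly for bounded $U_n$,
\[
 B_k=\prod_{l=0}^{k-1}\Bigl(1+\frac{2\sqrt n\,U_n-l}{n-l}\Bigr)=\exp\bigl(2\kappa U_n-\kappa^2/2+o(1)\bigr).
\]
If $U_n\le0$, then $B_k\le1$. If $U_n\ge0$, comparing the factors with indices $l$ and $l+k$ gives $B_{2k}\ge(1-3k/n)^kB_k^2$. So $B_k$ is bounded in $L^2$, by \eqref{eq:limit} with $2\kappa$ in place of $\kappa$.

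Let $U$ be a subsequential limit in law of $U_n$, taking values in $[-\infty,\infty]$. The preceding facts show that $U<\infty$ almost surely and that
\[
 \E e^{2\kappa U}=e^{\kappa^2/4}\qquad\text{for all }\kappa>0 .
\]
Letting $\kappa\downarrow0$ shows that $U>-\infty$ almost surely. The identity extends to $\operatorname{Re}\kappa>0$ by analyticity, and to the imaginary axis by dominated convergence. Hence $U$ has law $\mathcal N(0,\frac18)$. This law is symmetric, so the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALMT14} D. Amelunxen, M. Lotz, M. B. McCoy, and J. A. Tropp, \emph{Living on the edge: phase transitions in convex programs with random data}, Inf. Inference \textbf{3} (2014), 224--294.

\bibitem{BE98} J. Berg and A. Engel, \emph{Matrix games, mixed strategies, and statistical mechanics}, Phys. Rev. Lett. \textbf{81} (1998), 4999--5002.

\bibitem{CM26} R. Cosson and L. Massouli\'e, \emph{The value of random zero-sum games}, preprint (2026), arXiv:2601.07759.

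\bibitem{Cov66} T. M. Cover, \emph{The probability that a random game is unfair}, Ann. Math. Statist. \textbf{37} (1966), 1796--1799.

\bibitem{FM87} W. G. Faris and R. S. Maier, \emph{The value of a random game: the advantage of rationality}, Complex Systems \textbf{1} (1987), 235--244.

\bibitem{GNP17} L. Goldstein, I. Nourdin, and G. Peccati, \emph{Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula}, Ann. Appl. Probab. \textbf{27} (2017), 1--47.

\bibitem{Gor88} Y. Gordon, \emph{On Milman's inequality and random subspaces which escape through a mesh in $\R^n$}, Geometric Aspects of Functional Analysis, Lecture Notes in Math., vol. 1317, Springer, 1988, pp. 84--106.

\bibitem{Jon04} J. Jonasson, \emph{On the optimal strategy in a random game}, Electron. Commun. Probab. \textbf{9} (2004), 132--139.

\bibitem{LP26} B. Letwin and A. R. Polavarapu, \emph{On the smallest singular value of the product of random and deterministic matrices}, preprint (2026), arXiv:2607.06785.

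\bibitem{OT18} S. Oymak and J. A. Tropp, \emph{Universality laws for randomized dimension reduction, with applications}, Inf. Inference \textbf{7} (2018), 337--446.

\bibitem{Tal11} M. Talagrand, \emph{Mean field models for spin glasses. Volume I}, Springer, 2011.

\bibitem{TF65} R. M. Thrall and J. E. Falk, \emph{Some results concerning the kernel of a game}, SIAM Rev. \textbf{7} (1965), 359--375.

\bibitem{TOH15} C. Thrampoulidis, S. Oymak, and B. Hassibi, \emph{Regularized linear regression: a precise analysis of the estimation error}, Proc. 28th Conference on Learning Theory, PMLR \textbf{40} (2015), 1683--1709.

\end{thebibliography}

\end{document}
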